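\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\theoremstyle{plain}
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{prop}[dfn]{Proposition}
\newtheorem{assumption}[dfn]{Assumption}
\newtheorem{conjecture}[dfn]{Conjecture}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\H{{\mathbb H}}
\def\T{{\mathcal T}}
\def\B{{\mathcal B}}
\def\D{{\mathcal D}}
\def\g{{\mathfrak g}}
\def\eps{\epsilon}
\def\be{\beta}
\def\ga{\gamma}
\def\Ga{\Gamma}
\def\del{\delta}
\def\si{\sigma}
\def\la{\lambda}
\def\om{\omega}
\def\<{\langle}
\def\>{\rangle}

\begin{document}

\title{Noncoherence of all hyperbolic lattices in dimensions at least four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Wise's conjecture that every lattice in $O(n,1)$, $n\ge 4$, arithmetic or not, is noncoherent. The same holds for every lattice in $SU(n,1)$, $n\ge 4$, and in all but finitely many noncompact simple Lie groups. It also holds for torsion-free discrete groups of isometries of $\H^n$, $n\ge4$, whose critical exponent is close enough to $n-1$.
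\end{abstract}

\maketitle

\section{Introduction}

A group is {\em noncoherent} if it has a finitely generated subgroup which admits no finite presentation. Lattices in $SL(2,\R)$ and $SL(2,\C)$ are coherent, and they are expected to be the only exceptions.

\begin{conjecture}[Kapovich \cite{Kap}; Wise for $O(n,1)$]\label{conj}
If a semisimple Lie group without compact factors is locally isomorphic to neither $SL(2,\R)$ nor $SL(2,\C)$, then none of its lattices is coherent.
\end{conjecture}

For arithmetic lattices of the simplest type in $O(n,1)$, $n\ge4$, this follows from the work of Kapovich, Potyagailo and Vinberg \cite{KPV} and Agol \cite{Agol1}. Kapovich \cite{Kap} proved it for lattices of quaternionic type. The 2010 version of his paper assumed virtual fibering of arithmetic 3-manifolds, which is now a theorem \cite{Agol2}. Thus arithmetic lattices in $O(n,1)$ are known to be noncoherent for $n\ge 4$, $n\ne7$. Several explicit families of nonarithmetic lattices are noncoherent as well, see \cite{KPV} and the introduction of \cite{Kap}. As far as we know, the conjecture was open for the trialitarian lattices in dimension $7$, and for general nonarithmetic lattices in every dimension $n\ge 4$.

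We remove both the arithmeticity hypothesis and the restriction $n\neq 7$.

\begin{thm}\label{thm:main}
Every lattice in $O(n,1)$, $n\ge 4$, is noncoherent. More precisely, it contains a noncoherent convex-cocompact subgroup which is the fundamental group of a compact nonpositively curved square complex of positive Euler characteristic.
\end{thm}

The proof uses only the invariant measure on $\Ga\backslash G$, so it applies to other Lie groups. In section \ref{sec:other} we obtain the following two extensions.

\begin{thm}\label{thm:other}
Let $G$ be a connected semisimple Lie group with finite center. Suppose that some simple factor of $G$ is locally isomorphic to $SO(p,q)$, $SU(p,q)$ or $Sp(p,q)$ with $p\ge4$, $q\ge1$, or to one of
$$
SL(n,\R),\ SL(n,\C),\ SL(n,{\mathbf H}),\ SO(n,\C),\ Sp(2n,\R),\ Sp(2n,\C),\ SO^*(2n)
$$
with $n\ge5$. Then every lattice in $G$ is noncoherent.
\end{thm}

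This proves Conjecture \ref{conj} for all but finitely many noncompact simple Lie groups with finite center, up to local isomorphism. It covers every lattice in $SU(n,1)$, $n\ge4$; the uniform arithmetic ones of the simplest type were treated in \cite{Kap}. It says nothing about $SU(2,1)$, $SU(3,1)$, or Serre's question on $SL(3,\Z)$.

\begin{thm}\label{thm:gap}
For $n\ge 4$ there is $\eps_n>0$ such that $\la_0(\Ga\backslash\H^n)\ge\eps_n$ for every coherent torsion-free discrete subgroup $\Ga\subset Isom(\H^n)$. Here $\la_0$ is the bottom of the $L^2$-spectrum of the Laplacian.
\end{thm}

By \cite{Sullivan} and \cite{Buser}, the critical exponents of such groups are then bounded away from $n-1$, and the Cheeger constants of their quotients are bounded away from $0$. For free groups, Bowen \cite{Bowen2} proved this when $n$ is even and asked whether it holds when $n$ is odd.

Here is the plan of the proof. In section \ref{sec:W} we find a convex-cocompact right-angled reflection group $W\subset O(4,1)$ of Euler characteristic $1$. We would like to glue slightly deformed copies of its fundamental polyhedron inside $\Ga\backslash\H^n$. In sections \ref{sec:def} and \ref{sec:fin} we solve the gluing equations approximately, using the flexibility of the polyhedron. In section \ref{sec:glue} we make the solution exact by adding a small proportion of pieces with fewer faces. The resulting complex is $\pi_1$-injective and still has positive Euler characteristic. Its fundamental group is noncoherent by a recent theorem of Fisher, Linton and S\'anchez-Peralta \cite{FLS}, recalled in section \ref{sec:euler}.

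\medskip
{\bf Historical Remarks.} Coherence of 3-manifold groups is due to Scott \cite{Scott}. Kapovich and Potyagailo \cite{KP} found noncoherent discrete subgroups of $O(4,1)$, and Bowditch and Mess \cite{BM} found noncoherent uniform lattices. These examples, like those of \cite{KPV, Kap}, are assembled from fibered 3-manifold groups, which we do not use.

The idea of perturbing a fixed subgroup of $G$ into an arbitrary lattice is due to Bowen \cite{Bowen1}, who carried it out for free groups. Lemma \ref{finite} below is a version of his argument, and Proposition \ref{stable} is analogous to his stability theorem. Kahn and Markovic \cite{KM} built surface subgroups of uniform lattices in $SL(2,\C)$ by gluing nearly geodesic pieces. The use of all possible gluings at once in section \ref{sec:glue} is in the spirit of the proofs of Leighton's graph covering theorem and of the gluing equations in \cite{Agol2}.

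\section{Euler characteristic and coherence}\label{sec:euler}

We need the following special case of \cite[Theorem 1.2]{FLS}.

\begin{thm}[Fisher--Linton--S\'anchez-Peralta]\label{FLS}
Let $X$ be a finite connected aspherical 2-complex with $\chi(X)>0$. If $\pi=\pi_1(X)$ is infinite and embeds in a finitely generated right-angled Coxeter group, then $\pi$ is noncoherent.
\end{thm}

Since \cite{FLS} is a preprint, we include a version of their argument. It rests on a theorem of Kielak \cite[Theorem 5.2]{Kielak}, applied to a chain complex with two terms. Suppose that $\pi$ is a finitely generated RFRS group, and that a square matrix over $\Q\pi$ is invertible over the Linnell skew field $\D(\pi)$. Then there are a finite index subgroup $\pi'\subset\pi$ and an epimorphism $\pi'\to\Z$ with kernel $K$, such that the matrix, regarded over $\Q\pi'$, is invertible over the Novikov ring $\Q K((t))$ of twisted Laurent series.

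\begin{proof}
By \cite[Theorem 2.2]{Agol1} we can pass to a finite cover and assume that $\pi$ is RFRS. We have $b_2^{(2)}(\pi)\ge\chi(X)>0$. So the rank over $\D(\pi)$ of the boundary matrix $\partial_2$ of the universal cover is less than the number of 2-cells of $X$.

Choose an invertible submatrix of $\partial_2$ of maximal size. Its Schur complement vanishes over $\D(\pi)$. After passing to a further finite cover, we have $\pi/K\cong\Z$ and this submatrix is invertible over ${\mathcal N}=\Q K((t))$. Both ${\mathcal N}$ and $\D(\pi)$ embed, as $\Q\pi$-rings, in $\D(K)((t))$. Hence the Schur complement also vanishes over ${\mathcal N}$, and $H_2(\pi;{\mathcal N})\ne0$.

Suppose that $\pi$ is coherent. Then each finitely generated subgroup $K'\subset K$ has type $FP$, so its homology commutes with products of coefficient modules. As a $K$-module, ${\mathcal N}$ is a directed union of products of free modules. Thus $H_j(K';{\mathcal N})=0$ for $j\ge1$, and by taking the direct limit, $H_j(K;{\mathcal N})=0$ for $j\ge 1$. The exact sequence $H_2(K;{\mathcal N})\to H_2(\pi;{\mathcal N})\to H_1(K;{\mathcal N})$ gives a contradiction.
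\end{proof}

\section{A reflection group in $\H^4$}\label{sec:W}

Let $\varphi=(1+\sqrt5)/2$, and let $I\subset\R^4$ be the binary icosahedral group. It consists of the subgroup $H$ of the 24 Hurwitz units and the 96 even permutations of $\frac12(\pm\varphi,\pm1,\pm\varphi^{-1},0)$. These are the vertices of the regular 600-cell, which has 720 edges, twelve at each vertex. Each edge lies in five triangles. Two distinct vertices have inner product $\varphi/2$ if they span an edge, and at most $1/2$ otherwise.

Let $S$ be the set of triangles whose linear span is orthogonal to an element of $H$. We regard each $s\in S$ as a 3-element subset of $I$.

\begin{lem}
Every edge of the 600-cell lies in exactly one triangle of $S$.
\end{lem}

\begin{proof}
An edge has the form $\{g,ga\}$, where $a$ has real part $\varphi/2$. The twelve such elements $a$ are conjugate in $I$ and have order 10. The triangle with vertices $1$ and $\frac12(\varphi,1,\pm\varphi^{-1},0)$ is orthogonal to $(0,0,0,1)$. Hence some triangle containing $\{1,a\}$ is orthogonal to an element $\nu\in I$.

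Conjugation by $a$ cyclically permutes the five triangles containing $\{1,a\}$, and $a\nu a^{-1}=a^2\nu$. So the unit normals of the triangles containing $\{g,ga\}$ are $\pm ga^{2j}\nu$, $j\in\Z/5$. The element $a^2$ has order 5, which is prime to $|H|$, so it acts on $I/H$ as a 5-cycle. Thus $a^{2j}\nu H=g^{-1}H$ for exactly one $j$.
\end{proof}

Consequently $|S|=240$, each $i\in I$ belongs to six members of $S$, and
\begin{equation}\label{linear}
|s\cap s'|\le 1\quad\hbox{for distinct } s,s'\in S.
\end{equation}
Let $L$ be the bipartite graph on $I\sqcup S$ in which $i$ is adjacent to $s$ when $i\in s$. It has 360 vertices and 720 edges. Let $W$ be the right-angled Coxeter group whose generators are the vertices of $L$, with adjacent generators commuting. Its Euler characteristic is
$$
1-\tfrac{360}{2}+\tfrac{720}{4}=1.
$$

In $E=\R^{4,1}$ consider the vectors
$$
n_i=(i,\kappa),\qquad n_s=\Big(\sum_{i\in s}i,\ \varphi^2/\kappa\Big),\qquad \kappa=\sqrt{0.91}.
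$$

\begin{lem}\label{gram}
The vectors $n_u$, $u\in I\sqcup S$, are spacelike. After normalization to unit length, two distinct ones have product $0$ if the corresponding vertices are adjacent in $L$, and product less than $-1$ otherwise.
\end{lem}

\begin{proof}
We have $\<n_i,n_i\>=0.09$ and $\<n_s,n_s\>=3\varphi^2-\varphi^4/\kappa^2=0.322\ldots$. If $i\in s$, then $\<n_i,n_s\>=1+\varphi-\varphi^2=0$.

No five vertices of the 600-cell are pairwise joined by edges, since their Gram matrix would have rank 5. So for $s\ne s'$, one of the nine products between a vertex of $s$ and a vertex of $s'$ is at most $1/2$. By \eqref{linear}, at most one of them equals 1. For $i\ne j$, $i\notin s$ and $s\ne s'$ we get
\begin{align*}
\<n_i,n_j\>&\le \varphi/2-\kappa^2<-0.10,\\
\<n_i,n_s\>&\le 3\varphi/2-\varphi^2<-0.19,\\
\<n_s,n_{s'}\>&\le (3+7\varphi)/2-\varphi^4/\kappa^2<-0.36 .
\end{align*}
The lemma follows, as $0.19^2>0.09\cdot0.323$.
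\end{proof}

The polyhedron $P=\{x\in\H^4:\<x,n_u\>\le0 \hbox{ for all } u\}$ contains $o=(0,1)$ in its interior. By Lemma \ref{gram} and Poincar\'e's theorem (see \cite{Vinberg}), the reflections $r_u$ in the hyperplanes $n_u^\perp$ define a faithful action of $W$ with fundamental domain $P$. We identify $W$ with its image in $O(4,1)$.

\begin{lem}\label{qi}
The map $w\mapsto wo$ is a quasi-isometric embedding of $W$ in $\H^4$.
\end{lem}

\begin{proof}
This is standard, cf.\ \cite{DH}. Let $2\rho>0$ be the least distance between the hyperplanes of two distinct nonadjacent vertices. An open $\rho$-ball centered in $P$ meets at most two of the hyperplanes, and if it meets two, they are orthogonal. Reflecting a point of the ball in those hyperplanes which separate it from $P$ keeps it in the ball and brings it into $P$. So every open $\rho$-ball in $\H^4$ is covered by at most four chambers $wP$, whose elements $w$ are within word distance 2 of each other. Covering the segment from $o$ to $wo$ by overlapping balls bounds $|w|$ linearly in terms of $d(o,wo)$.
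\end{proof}

\begin{dfn}
A closed unimodular subgroup $G\subset GL(N,\R)$ is {\em admissible} if there is a decomposition $\R^N=E^k\oplus\R^l$, $k\ge1$, such that $G$ contains $O(4,1)$, acting diagonally on $E^k$ and trivially on $\R^l$.
\end{dfn}

The main example is $G=O(n,1)$, $n\ge4$. Until the end of section \ref{sec:proof} we fix an admissible group $G$ with a proper left-invariant metric inducing its topology. Let $U_R$ be the closed $R$-ball about $1$.

\begin{prop}\label{stable}
There are $\eps>0$ and $\ell\ge1$ with the following property. For every nonempty reduced word $u_1\cdots u_n$ in $W$ and all $e_1,\dots,e_n\in U_\eps$, the element
$$
g=r_{u_1}e_1\cdots r_{u_n}e_n
$$
is nontrivial. If $n\ge\ell$, then $\|g\|\ge 2^{n/(2\ell)}$.
\end{prop}

\begin{proof}
We use the standard Euclidean norm on $E^k\oplus \R^l$. The singular values of $w\in W$ on $E$ are $e^{d},1,1,1,e^{-d}$, where $d=d(o,wo)$. Hence $w/\|w\|$ is within $1/\|w\|$ of an operator $Q_w$ which vanishes on $\R^l$ and acts on all copies of $E$ by the same operator of rank one and norm one. Note that $|Q_wQ_{w'}x|=\|Q_wQ_{w'}\|\,|Q_{w'}x|$ for all $x$.

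By Lemma \ref{qi} and the Morse lemma, there is $0<c\le1/3$ such that $\|ww'\|\ge3c\|w\|\|w'\|$ whenever $|ww'|=|w|+|w'|$. Choose an integer $\ell$ so that $\|w\|\ge4/c^2$ when $|w|\ge\ell$. For the finitely many words with $n<\ell$, the proposition holds by continuity.

Cut a longer word into subwords $w_1,\dots,w_p$ of lengths between $\ell$ and $2\ell$, and put $Q_j=Q_{w_j}$. Then $\|Q_{j-1}Q_j\|\ge2c$. If $\eps$ is small in terms of $\ell$ and $c$, the corresponding factors of $g$ have the form $\|w_j\|(Q_j+\Delta_j)$ with $\|\Delta_j\|\le c^2/2$.

Suppose that $|Q_jx|\ge c|x|$, and let $y=(Q_j+\Delta_j)x$. Then $|\Delta_jx|\le\frac c2|Q_jx|$, so $\frac12|Q_jx|\le|y|\le\frac32|Q_jx|$. It follows that
$$
\|w_j\|\,|y|\ge2|x|,\qquad |Q_{j-1}y|\ge\tfrac32c\,|Q_jx|\ge c|y|\quad (j>1).
$$
Start with a unit vector $x$ such that $|Q_px|=1$. Induction gives $|gx|\ge2^p$.
\end{proof}

\section{Deformations of the faces}\label{sec:def}

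In this section we let the faces of $P$ indexed by $I$ move separately, each carrying its own copies of the six adjacent reflections. No discrete subgroup of $G$ other than $W$ is involved yet. From now on $\eta=10^{-6}$.

For $i\in s$, the orbit of $r_s$ under conjugation by the centralizer of $r_i$ in $G$ is a homogeneous manifold. It consists of involutions commuting with $r_i$. For each $i$, fix a closed coordinate ball $\T_i$ centered at $(r_s)_{s\ni i}$ in the product of these six manifolds. Its points $\tau=(\tau_s)_{s\ni i}$ are called {\em shapes}. Put
$$
Z_i=G\times\T_i,\qquad Z_s=\prod_{i\in s}Z_i,\qquad Z=\prod_{i\in I}Z_i,
$$
with the products of Haar and Lebesgue measures. Let $z^0\in Z$ be the point with coordinates $(1,(r_s)_{s\ni i})$. The group $G$ acts on $Z_i$ by left multiplication. This action commutes with the measure-preserving involutions
$$
T_i(g,\tau)=(gr_i,\tau),\qquad T_s(g,\tau)=(g\tau_s,\tau)\quad(s\ni i),
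$$
and $T_i$ commutes with each $T_s$. We let $T_s$ act diagonally on $Z_s$.

Number the elements of each $s\in S$ by $1,2,3$. Given $z=(z_1,z_2,z_3)\in Z_s$ with $z_j=(g_j,\tau_j)$, consider the three involutions $t_j=g_j\tau_{j,s}g_j^{-1}$, and define
$$
\si_s(z)=t_1\cdot T_s(z)=(z_1,\ t_1t_2z_2,\ t_1t_3z_3).
$$
This is an involution of $Z_s$. It preserves the measure, since for fixed $z_1$ it acts on $z_2$ and $z_3$ by $T_s$ followed by a fixed left translation. It replaces $t_j$ by $t_1t_jt_1$.

Let $\g$ be the Lie algebra of $G$, and let $P_u=\frac12(1-Ad(r_u))$. For $t$ near $r_s$ in its conjugacy class, choose $k(t)\in G$ smoothly so that $t=k(t)r_sk(t)^{-1}$ and $k(r_s)=1$. Near the base point of $Z_s$ we measure the disagreement of the $t_j$ by
$$
a_s(z)=\big(Ad(k(t_1))^{-1}\log(t_jt_1)\big)_{j=2,3}\in(P_s\g)^2 .
$$
The values lie in $P_s\g$ because conjugation by $t_1$ inverts $t_jt_1$. From the definitions we get, in local coordinates,
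\begin{equation}\label{odd}
a_s\circ\si_s=-a_s,\qquad |\si_s(z)-z|=O(|a_s(z)|).
\end{equation}

\begin{lem}\label{three}
If $v_1,v_2,v_3$ are distinct neighbors of $u$ in $L$, then the map $\g\to\bigoplus_j P_uP_{v_j}\g$, $\xi\mapsto(P_uP_{v_j}\xi)_j$, is onto.
\end{lem}

\begin{proof}
The statement makes sense for any representation of $O(4,1)$, and it passes to direct sums and direct summands. By complete reducibility, $\g$ is a direct summand of $End(\R^N)$, which is a sum of copies of $E\otimes E$, $E$ and $\R$. On $E$ and on $\R$ we have $P_uP_{v_j}=0$.

Identify $E\otimes E$ with the space of bilinear forms on $E$. Then $P_uP_{v_j}\xi$ is determined by $\xi(n_u,n_{v_j})$ and $\xi(n_{v_j},n_u)$. So it suffices to show that $n_u,n_{v_1},n_{v_2},n_{v_3}$ are linearly independent. By Lemma \ref{gram}, the normalized Gram determinant of the last three vectors is $1-a^2-b^2-c^2+2abc$ with $a,b,c<-1$, which is negative. The vector $n_u$ is spacelike and orthogonal to all three.
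\end{proof}

\begin{lem}\label{subm}
For each $s_0\in S$, the map
$$
z\mapsto\big((z_i)_{i\in s_0},\ (a_s(z))_{s\ne s_0}\big)
$$
is a submersion at $z^0$. So is the map $z\mapsto(a_s(z))_{s\in S}$.
\end{lem}

\begin{proof}
Use the coordinates $g_i=\exp\xi_i$ and $\tau_{i,s}=\exp(\zeta_{i,s})r_s\exp(-\zeta_{i,s})$, where $\xi_i\in\g$ and $\zeta_{i,s}\in P_s\g\cap\ker P_i$. To first order,
$$
g_i\tau_{i,s}g_i^{-1}=\exp(2x_{i,s})r_s,\qquad x_{i,s}=P_s\xi_i+\zeta_{i,s}.
$$
Thus $da_s=2(x_{2,s}-x_{1,s},\ x_{3,s}-x_{1,s})$. In particular, $a_s$ is a submersion at the base point of $Z_s$, so the second assertion follows from the first.

Suppose that $\xi_i$ and all $\zeta_{i,s}$ are given for $i\in s_0$, together with arbitrary $c_{i,s}\in P_s\g$ for all pairs $i\in s$ with $s\ne s_0$. It suffices to find the remaining $\xi_i,\zeta_{i,s}$, and vectors $\nu_s\in P_s\g$, such that
\begin{equation}\label{system}
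P_s\xi_i+\zeta_{i,s}=\nu_s+c_{i,s}\qquad(i\in s,\ s\ne s_0).
\end{equation}
Call $s\ne s_0$ {\em near} if it meets $s_0$. By \eqref{linear}, a near triangle contains exactly one $i\in s_0$, and we use the corresponding equation to define $\nu_s$.

For $i\notin s_0$, equation \eqref{system} can be solved for $\zeta_{i,s}$ as soon as
\begin{equation}\label{system2}
P_iP_s\xi_i=P_i(\nu_s+c_{i,s}).
\end{equation}
By \eqref{linear} again, such an $i$ lies in at most three near triangles, one for each element of $s_0$. Lemma \ref{three} with $u=i$ provides $\xi_i$ satisfying \eqref{system2} for these triangles. Finally, if $s$ is disjoint from $s_0$, then Lemma \ref{three} with $u=s$ provides $\nu_s$ satisfying \eqref{system2} for the three elements $i\in s$.
\end{proof}

By a {\em marginal} of a function on a product we mean the result of integrating out the other variables.

\begin{prop}\label{density}
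Every neighborhood of $z^0$ contains the support of a smooth compactly supported function $f\ge0$ with $\int f=1$, whose marginals $f_s$ on $Z_s$ satisfy
$$
\|f_s\circ\si_s-f_s\|_{L^1}\le\eta\qquad(s\in S).
$$
\end{prop}

\begin{proof}
Take a smooth $f^0\ge0$ with $f^0(z^0)>0$. Make its support so small that all the maps in Lemma \ref{subm} are submersions on it, and that it projects into a compact $\si_s$-invariant subset $O_s\subset Z_s$ on which $a_s$ is a submersion and \eqref{odd} holds. Let $\rho_\del$ be an even smooth approximate identity on each of the spaces $(P_s\g)^2$, supported in the $\del$-ball. Put
$$
f^\del(z)=f^0(z)\prod_{s\in S}\rho_\del(a_s(z)).
$$
As $(a_s)_{s\in S}$ is a submersion vanishing at $z^0$, the integral of $f^\del$ has a positive limit as $\del\to0$.

Fix $s$, and push $f^0dz$ forward by the first map of Lemma \ref{subm} with $s_0=s$. The image has a smooth compactly supported density $h(z,a')$, where $z\in Z_s$ and $a'=(a_{s'})_{s'\ne s}$. The marginal of $f^\del$ on $Z_s$ is
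$$
f^\del_s=(\rho_\del\circ a_s)\,h_\del,\qquad h_\del(z)=\int h(z,a')\prod_{s'\ne s}\rho_\del(a_{s'})\,da' .
$$
The functions $h_\del$ are supported in $O_s$ and are Lipschitz uniformly in $\del$. By \eqref{odd}, $|f_s^\del\circ\si_s-f_s^\del|$ is at most a constant times $\del\cdot(\rho_\del\circ a_s)$ on $O_s$, and it vanishes elsewhere. Its integral is $O(\del)$, since $a_s$ is a submersion. Take $f=f^\del/\int f^\del$ with $\del$ small.
\end{proof}

\section{Finite approximations}\label{sec:fin}

Choose $R_0$ so that $U_{R_0}$ contains all $r_u$ and all $g\tau_sg^{-1}$ with $g\in U_1$, $\tau\in\T_i$, $i\in s$. Put
$$
R_1=R_0/\eta,\qquad R=R_1+1+2R_0 .
$$
These numbers depend only on $G$. Let $\Ga\subset G$ be a discrete subgroup. We equip $M=\Ga\backslash G$ with a right-invariant measure $m$ and the metric $d(x,y)=\min\{d(1,g):xg=y\}$.

\begin{assumption}\label{folner}
There is a compact set $A\subset M$ with $m(A)>0$ and $m(AU_R)\le(1+\eta)m(A)$.
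\end{assumption}

Every lattice satisfies this assumption, since $A$ can be taken to have almost full measure. We keep the assumption in this section and the next, and normalize $m(A)=1$.

Let $Y_i=\Ga\backslash Z_i=M\times\T_i$ and $Y_s=\prod_{i\in s}Y_i$. The involutions $T_i,T_s$ descend to measure-preserving involutions of $Y_i$. Define compact $T_i$-invariant subsets of $Y_i$ by
$$
K_i=(AU_{R_1+1}\cup AU_{R_1+1}r_i)\times\T_i,\qquad K_i'=K_i\cup\bigcup_{s\ni i}T_sK_i .
$$
Then $K_i'\subset AU_R\times\T_i$.

Let $f$ be as in Proposition \ref{density}, with all $g_i\in U_1$ on its support. Put $\psi(x)=\max(0,1-d(x,A)/R_1)$. For $x\in M$ and $z_i=(g,\tau)$ write $xz_i=(xg,\tau)$. Let $F$ be the density of the image of $\psi(x)f(z)\,dx\,dz$ under the submersion
$$
M\times Z\to\prod_{i\in I}Y_i,\qquad(x,z)\mapsto(xz_i)_{i\in I}.
$$
The function $F$ is continuous and supported in $\prod K_i$, and $\int F=\int\psi\ge1$. Denote its marginals on $Y_i$ and $Y_s$ by $F_i$ and $F_s$. For $i\in s$, let $J_{s,i}$ be the marginal on $Y_i$ of
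$$
J_s=|F_s\circ T_s-F_s| .
$$
The point of the next lemma is that its bound does not depend on $x$.

\begin{lem}\label{load}
There are continuous functions $b_i\ge0$ on $\T_i$ with $\int b_i\le1+12\eta$, such that
$$
F_i(x,\tau)+\sum_{s\ni i}J_{s,i}(x,\tau)\le b_i(\tau)\qquad\hbox{for all }(x,\tau)\in Y_i .
$$
\end{lem}

\begin{proof}
The involution $(x,z)\mapsto(xt_1,\si_sz)$ of $M\times Z_s$ preserves the measure and covers the involution $T_s$ of $Y_s$. Hence $F_s\circ T_s-F_s$ is the push-forward of the density
$$
\psi(xt_1)f_s(\si_sz)-\psi(x)f_s(z).
$$
If $f_s(z)\ne0$, then $t_1\in U_{R_0}$, and so $|\psi(xt_1)-\psi(x)|\le\eta$. Thus the absolute value of this density is at most
$$
e_s(z)=|f_s(\si_sz)-f_s(z)|+\eta f_s(z),\qquad\hbox{and}\quad \int e_s\le2\eta .
$$
Since $m$ is right-invariant, the image of $e_s(z)\,dx\,dz$ under $(x,z)\mapsto xz_i$ has a density which depends only on $\tau$, namely the marginal of $e_s$ on $\T_i$. This marginal bounds $J_{s,i}$. Likewise the marginal of $f$ on $\T_i$ bounds $F_i$. Let $b_i$ be the sum of these seven marginals. All the functions involved are continuous, so the inequality holds everywhere.
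\end{proof}

We now replace each $Y_i$ by a finite set, following Bowen \cite{Bowen1}. Below, $o(1)$ denotes a quantity which tends to zero as $q\to\infty$, uniformly in all other variables, with $\Ga$ and $f$ fixed.

\begin{lem}\label{finite}
For a sequence of integers $q\to\infty$ and all $i\in I$, there are finite sets $V_i$, maps $y:V_i\to K_i'$, and involutions $T_i$ and $T_s$ $(s\ni i)$ of $V_i$, such that:

1. $T_i$ commutes with each $T_s$. Neither $T_i$ nor $T_iT_s$ has fixed points.

2. $T_s$ moves every $v$ with $y(v)\in K_i$.

3. $y(T_iv)=T_iy(v)$. If $T_sv\ne v$, then $y(T_sv)$ is within $o(1)$ of $T_sy(v)$.

4. On each orbit of the group generated by these involutions, the shape of $y(v)$ varies by $o(1)$.

5. The measures $q^{-1}\sum_{v\in V_i}\del_{y(v)}$ converge weakly to the measure of $Y_i$ restricted to $K_i'$.
\end{lem}

\begin{proof}
Partition $\T_i$ into finitely many small Borel sets. For each $s\ni i$, partition $K_i\cup T_sK_i$ into finitely many small Borel cells, each lying over a single member of the partition of $\T_i$. By taking the common refinement with its image, we can assume that $T_s$ permutes the cells.

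Let $Q$ range over the atoms of positive measure of the algebra of subsets of $K_i'$ generated by all the cells. The measures of the atoms form a positive solution of the system
$$
\sum_{Q\subset C}x_Q=\sum_{Q\subset T_sC}x_Q\qquad(s\ni i,\ C\hbox{ a cell for } s).
$$
This system has integer coefficients, so it has positive rational solutions arbitrarily close to the given one. Write such a solution as $x_Q=n_Q/q$, with all $n_Q$ even and with $q$ large and independent of $i$.

Let $V_i^0$ have $n_Q$ elements for each $Q$, and let $y$ send them to a point of $Q$. By the equations, there is an involution $T_s$ of $V_i^0$ which, for each cell $C$ for $s$, maps $y^{-1}(C)$ onto $y^{-1}(T_sC)$ without fixed points. Let it fix all remaining elements.

Finally put $V_i=V_i^0\times\{0,1\}$, $y(v,0)=y(v)$ and $y(v,1)=T_iy(v)$. Let $T_s$ act on the first factor, and let $T_i$ exchange $0$ and $1$. The five properties follow as the diameters of the cells and the total error of the rational approximation tend to zero.
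\end{proof}

\section{A gluing theorem}\label{sec:glue}

\begin{thm}\label{glue}
Suppose that $\Ga$ satisfies Assumption \ref{folner}. For every $\eps>0$ there are a nonempty finite set $\Omega$ with a right action of $W$ and a map $p:\Omega\to AU_R$, such that:

a) If a generator $u$ moves $\om$, then $p(\om u)\in p(\om)r_uU_\eps$.

b) If two adjacent generators $u,v$ both move $\om$, then $uv$ moves $\om$.

c) At least $\frac{359}{360}|\Omega|$ points are moved by every generator.
\end{thm}

\begin{proof}
We first choose $f$ with small support, and then take $q$ large in Lemma \ref{finite}.

\medskip
{\bf Step 1. Blocks.} We will construct a finite set $\B$ of {\em blocks}. A block $\be$ carries a {\em label} $\la_i(\be)\in V_i$ for each $i$ in some nonempty subset of $I$. Different blocks may carry the same labels. Let $\B_i$ be the set of blocks for which $\la_i$ is defined. The {\em load} of $v\in V_i$ is the number of blocks with label $v$. There are three kinds of blocks.

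For each $v\in\prod_{i\in I}V_i$, take $\lfloor qF(y(v))\rfloor$ {\em full} blocks with the labels $v$. For $v\in V_s=\prod_{i\in s}V_i$, let $\mu_s(v)$ be the number of full blocks carrying the three labels $v$. By part 5 of Lemma \ref{finite} and uniform continuity of $F$, there are $q^{121}(\int F+o(1))$ full blocks, and
\begin{equation}\label{mu}
\mu_s(v)=q^{118}\big(F_s(y(v))+o(1)\big).
\end{equation}
Similarly, the full blocks contribute $q^{120}(F_i(y(v))+o(1))$ to the load of $v\in V_i$.

Next, for each $s\in S$ and $v\in V_s$, add $\max(0,\mu_s(T_sv)-\mu_s(v))$ {\em triple} blocks, carrying only the three labels $v$. If this number is positive, then $T_sv$ occurs in a full block, so $T_s$ moves all three coordinates of $v$ by part 2 of Lemma \ref{finite}. By part 3 and \eqref{mu}, the number of blocks added is therefore at most $q^{118}(J_s(y(v))+o(1))$. Summing over two of the coordinates and applying Lemma \ref{load}, we see that the load of $v\in V_i$ is now at most
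\begin{equation}\label{bound}
q^{120}\big(b_i(\tau(v))+o(1)\big),
\end{equation}
where $\tau(v)$ is the shape of $y(v)$.

Lastly, add {\em single} blocks, carrying one label each, so as to raise the load of each $v\in V_i$ to the maximum of the loads on its orbit. By part 4 of Lemma \ref{finite}, the bound \eqref{bound} still holds. Summing it over $V_i$ gives
$$
|\B_i|\le q^{121}\big((1+\eta)(1+12\eta)+o(1)\big).
$$
So for large $q$, the number $|\B_i|$ is at most $1+14\eta$ times the number of full blocks. The proportion of blocks which are not full is then at most $120\cdot14\eta<1/360$.

\medskip
{\bf Step 2. Gluing across $s\in S$.} By \eqref{linear}, the number of labels of a block which are indexed by elements of $s$ is $0$, $1$ or $3$. It equals $3$ only for the full blocks and for the triple blocks added for $s$. Divide $\B$ into classes according to these labels.

The class of a triple $v\in V_s$ has $\max(\mu_s(v),\mu_s(T_sv))$ elements, as does the class of $T_sv$. If it is nonempty, then $T_s$ moves all three coordinates of $v$.

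The size of the class of a single label $v\in V_i$, $i\in s$, is the load of $v$ minus the total size of the classes of triples containing $v$. Both terms are unchanged when $v$ is replaced by $T_sv$.

Hence there is an involution $\theta_s$ of $\B$ which exchanges the classes of $v$ and $T_sv$ whenever $T_sv\ne v$, and fixes all other blocks. For $i\in s$ it preserves $\B_i$, and for $\be\in\B_i$ we have
\begin{equation}\label{theta}
\la_i(\theta_s\be)=T_s\la_i(\be),\qquad \theta_s\be=\be\iff T_s\la_i(\be)=\la_i(\be).
\end{equation}

\medskip
{\bf Step 3. Gluing across $i\in I$.} Let $\Pi_i$ be the set of all involutions $\pi_i$ of $\B$ which fix the complement of $\B_i$ pointwise and satisfy $\la_i\circ\pi_i=T_i\circ\la_i$ on $\B_i$. This set is nonempty because the loads are $T_i$-invariant. For $s\ni i$, it is invariant under conjugation by $\theta_s$, by \eqref{theta} and because $T_s$ commutes with $T_i$. Put
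$$
\Omega=\B\times\prod_{i\in I}\Pi_i .
$$
For $\pi=(\pi_i)$ define $\pi^s$ by $\pi^s_i=\theta_s\pi_i\theta_s$ if $i\in s$, and $\pi^s_i=\pi_i$ otherwise. Let the generators of $W$ act by the involutions
$$
(\be,\pi)\,i=(\pi_i\be,\pi),\qquad
(\be,\pi)\,s=\begin{cases}(\theta_s\be,\pi^s)&\hbox{if }\theta_s\be\ne\be,\\ (\be,\pi)&\hbox{if }\theta_s\be=\be.\end{cases}
$$

We check that $i$ and $s$ commute at $\om=(\be,\pi)$ when $i\in s$. If $\be\notin\B_i$, then $i$ fixes both $\om$ and $\om s$. If $\be\in\B_i$ and $T_s$ fixes $\la_i(\be)$, then $T_s$ also fixes $T_i\la_i(\be)$. So $s$ fixes both $\om$ and $\om i$, by \eqref{theta}. In the remaining case $\theta_s$ moves both $\be$ and $\pi_i\be$, and
$$
(\om i)s=(\theta_s\pi_i\be,\pi^s)=(\pi_i^s\theta_s\be,\pi^s)=(\om s)i .
$$
Thus we have an action of $W$.

Only in the last case is $\om$ moved by both generators. In that case the block $\theta_s\pi_i\be$ has the label $T_sT_i\la_i(\be)\ne\la_i(\be)$, which proves (b). Every generator moves $(\be,\pi)$ when $\be$ is full, so Step 1 gives (c).

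\medskip
{\bf Step 4. Positions.} Call the $M$-coordinate of $y(v)$ the {\em position} of $v$. Choose one label of each block $\be$, and let $p(\be,\pi)\in AU_R$ be its position. In what follows, ``close'' means arbitrarily close, once the support of $f$ is small and then $q$ is large.

The labels of a full block have positions $xg_i$, with a common $x\in M$ and all $g_i$ close to $1$. Their shapes are close to the central ones. The labels of a triple block are obtained from three labels of a full block by $T_s$, so their positions are all close to the corresponding point $xr_s$. Hence the positions of the labels of any one block are close to each other.

Moreover, every label in use lies in the orbit of a label of a full block. By part 4 of Lemma \ref{finite}, its shape is close to the central one.

If $u$ moves $(\be,\pi)$, then some label $v$ of $\be$ is replaced by $T_uv\ne v$. By part 3 of Lemma \ref{finite}, this multiplies the position of $v$ on the right by an element close to $r_u$. This proves (a).
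\end{proof}

\section{Proof of noncoherence}\label{sec:proof}

\begin{thm}\label{general}
Let $G$ be admissible, and let $\Ga\subset G$ be a discrete subgroup satisfying Assumption \ref{folner}. Then $\Ga$ contains a noncoherent subgroup isomorphic to $\pi_1(X)$, where $X$ is a compact connected nonpositively curved square complex with $\chi(X)>0$.
\end{thm}

\begin{proof}
Since $AU_R$ is compact, there is a neighborhood $O$ of $1$ in $G$ in which no nontrivial element fixes a point of $AU_R$. Choose $\eps$ as in Proposition \ref{stable}, and so small that $O$ contains the sets $(r_uU_\eps)^2$ for all $u$ and $(r_uU_\eps r_vU_\eps)^2$ for all adjacent $u,v$. Let $\Omega$ and $p$ be given by Theorem \ref{glue}.

Form a square complex with vertex set $\Omega$. It has an edge labeled $u$ for each 2-element orbit of a generator $u$, and a square for each 4-element orbit of a subgroup $\<u,v\>$ with $u,v$ adjacent. By (b), the link of $\om$ is the full subgraph $L_\om\subset L$ spanned by the generators which move $\om$. As $L$ is a simple bipartite graph, the complex is nonpositively curved, so its components are aspherical \cite{BH}.

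By (c), there is a component $X$ in which $L_\om=L$ for at least $359/360$ of the vertices. We have
$$
\chi(X)=\sum_{\om\in X^0}\Big(1-\tfrac12\#\{\hbox{vertices of }L_\om\}+\tfrac14\#\{\hbox{edges of }L_\om\}\Big).
$$
A summand equals $1$ if $L_\om=L$, and is at least $-179$ in any case. Hence
\begin{equation}\label{chi}
\chi(X)\ge|X^0|/2>0 .
\end{equation}

Fix a base vertex $\om_0\in X$ with $L_{\om_0}=L$. We claim that a shortest edge loop in a nontrivial class of $\pi_1(X,\om_0)$ is labeled by a nonempty reduced word. Otherwise, by Tits' solution of the word problem \cite{Davis}, its label contains a subword $uv_1\cdots v_ku$, $k\ge0$, with all $v_j$ adjacent to $u$. Two consecutive edges with adjacent labels span a square. So we can homotope the first $u$ past $v_1,\dots,v_k$ and cancel it with the second. This shortens the loop, and the claim follows.

In particular, reading labels embeds $\pi_1(X)$ in $W$. If $\pi_1(X)$ were finite, then $X$ would be contractible, and \eqref{chi} would give $|X^0|\le2$. But then two edges at $\om_0$ would form a loop with label $uv\ne1$ in $W$, a contradiction. So $\pi_1(X)$ is infinite, and it is noncoherent by Theorem \ref{FLS}.

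It remains to embed $\pi_1(X)$ in $\Ga$. Choose lifts $\tilde p(\om)\in G$ of the points $p(\om)$. By (a), for each oriented edge from $\om$ to $\om u$ we can choose $\ga\in\Ga$ and $e\in U_\eps$ with
$$
\ga\,\tilde p(\om u)=\tilde p(\om)r_ue .
$$
For an edge loop based at $\om$ with label $u_1\cdots u_n$, these equations give
\begin{equation}\label{hol}
\tilde p(\om)^{-1}\ga_1\cdots\ga_n\,\tilde p(\om)=r_{u_1}e_1\cdots r_{u_n}e_n .
\end{equation}
So the right hand side fixes $p(\om)$. If the loop is an edge followed by its inverse, or the boundary of a square, then the right hand side lies in $O$ and is therefore trivial. Thus the products $\ga_1\cdots\ga_n$ define a homomorphism $\pi_1(X)\to\Ga$. It is injective by \eqref{hol}, the claim above, and Proposition \ref{stable}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The group $O(n,1)$ is admissible for $n\ge4$, and lattices satisfy Assumption \ref{folner}. So Theorem \ref{general} applies. By \eqref{hol} and Proposition \ref{stable}, the norm of the image of an element of $\pi_1(X)$ grows exponentially with its word length. Hence the orbit map $\pi_1(X)\to\H^n$ is a quasi-isometric embedding, and the subgroup is convex-cocompact.
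\end{proof}

\section{Other Lie groups and groups of infinite covolume}\label{sec:other}

\begin{proof}[Proof of Theorem \ref{thm:other}]
The following groups are admissible in their standard representations, regarded over $\R$:

1. $O(p,q)$, $U(p,q)$ and $Sp(p,q)$, for $p\ge4$, $q\ge1$.

2. $O(n,\C)$, and the groups of volume-preserving linear automorphisms of $\R^n$, $\C^n$ and ${\mathbf H}^n$, for $n\ge5$.

3. $Sp(2n,\R)$, $Sp(2n,\C)$ and $SO^*(2n)$, for $n\ge5$. Each of these contains $U(4,1)$ in the standard way.

The product of an admissible group with a connected adjoint semisimple group is again admissible, by enlarging the summand $\R^l$. So, for $G$ as in the theorem, a finite cover of the adjoint group of $G$ is a closed normal cocompact subgroup of an admissible group. Project a lattice of $G$ to the adjoint group, and take its preimage in this cover. The result is a lattice in an admissible group, so it is noncoherent by Theorem \ref{general}. Finally, a group is coherent if and only if its quotient by a finite normal subgroup is.
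\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
Let $G=O(n,1)$, and suppose that $\la_0(\Ga\backslash\H^n)<\del^2$. By Theorem \ref{general}, it suffices to verify Assumption \ref{folner} when $\del$ is small in terms of $n$. The constants $C_j$ below depend only on $n$.

Take a smooth compactly supported function on $\Ga\backslash\H^n$ with Rayleigh quotient less than $\del^2$. Let $h$ be its pull-back to $M$, normalized by $\|h\|_2=1$. Using the Cartan decomposition and integrating along geodesics, we get $\|h(\cdot\,g)-h\|_2\le C_1\del$ for $g\in U_{R+1}$. By the Cauchy--Schwarz inequality, $\|h^2(\cdot\,g)-h^2\|_1\le2C_1\del$. Integrating over $g$ and over the levels $t>0$, we find a compact set $A'=\{h^2\ge t\}$ of positive measure with
\begin{equation}\label{level}
\int_{U_{R+1}}m(A'\triangle A'g^{-1})\,dg\le C_2\del\,m(A').
\end{equation}

Let $A$ be the compact set of those $x\in A'$ for which $xg\in A'$ for at least half, in measure, of the elements $g\in U_1$. Suppose that $x$ lies in $A'\setminus A$ or in $AU_R\setminus A'$. Then exactly one of $x$ and $xg$ lies in $A'$, for a set of $g\in U_{R+1}$ whose measure is at least half that of $U_1$. By \eqref{level}, such points $x$ have total measure at most $C_3\del\,m(A')$. Hence
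$$
m(A)\ge(1-C_3\del)m(A'),\qquad m(AU_R)\le(1+C_3\del)m(A'),
$$
which gives Assumption \ref{folner} for small $\del$.
\end{proof}

\end{document}
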